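\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{defn}[equation]{Definition}

\def\R{\mathbb R}
\def\N{\mathbb N}
\def\A{\mathbb A}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\g{\mathfrak g}
\def\a{\mathfrak a}
\def\h{\mathfrak h}
\def\sG{{\sf G}}
\def\sK{{\sf K}}
\def\sH{{\sf H}}
\def\calZ{\mathcal Z}
\def\calE{\mathcal E}
\def\calF{\mathcal F}
\def\calH{\mathcal H}
\def\calI{\mathcal I}
\def\calL{\mathcal L}
\def\calX{\mathcal X}
\def\calY{\mathcal Y}
\def\ra{\rightarrow}
\def\eps{\varepsilon}
\def\fin{{\rm fin}}
\def\umg{C^\infty_{umg}([G])}
\DeclareMathOperator{\Cl}{Cl}
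\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[]{On spectral synthesis for semisimple symmetric spaces and for automorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the semisimple symmetric spaces and the adelic quotients of semisimple groups on which the analogue of Schwartz's theorem on mean-periodic functions is true. On a semisimple symmetric space, every closed invariant space of smooth functions is the closure of its $K$-finite, $\calZ(\g)$-finite vectors if and only if the split rank is at most one. This extends the theorem of Ehrenpreis and Mautner on ${\rm PSL}_2(\R)$ to all groups of real rank one. Its one-sided version is shown to fail for every non-compact semisimple group. For a semisimple group $G$ over a number field $F$, every closed invariant space of functions of uniform moderate growth on $G(F)\backslash G(\A)$ is the closure of its automorphic forms if and only if the $F$-rank is at most one. In higher rank there are non-zero such spaces without any non-zero automorphic form.
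\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{Context}
In 1947, L.\ Schwartz \cite{schwartz} proved that every closed translation-invariant subspace of $C^\infty(\R)$ is the closure of the exponential polynomials which it contains. For a semisimple Lie group, the part of the exponential polynomials is played by the vectors which are finite under a maximal compact subgroup and under the center $\calZ(\g)$ of the enveloping algebra. On an arithmetic quotient these are the automorphic forms. The problem of {\it spectral synthesis} asks whether such vectors are dense in every closed invariant space of functions. The weaker problem of {\it spectral analysis} asks whether every non-zero such space contains a non-zero one.

Ehrenpreis and Mautner \cite{em} opened the subject in 1959 by proving spectral synthesis for two-sided invariant spaces on ${\rm PSL}_2(\R)$, and Rashevskii \cite{rash} treated ${\rm SL}_2(\C)$. For general groups of real rank one, Bagchi--Sitaram \cite{bs} settled the case of functions which are bi-invariant under a maximal compact subgroup, and Wawrzy\'nczyk \cite{waw} that of functions on the Riemannian symmetric space. In the opposite direction, Gurevich \cite{gur} showed that Schwartz's theorem fails on $\R^n$ for $n\geq2$, and Berenstein--Gay \cite{bg} carried this failure over to Riemannian symmetric spaces of higher rank. See also Weit \cite{weit} for the Euclidean motion group.

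As far as we know, the problem of Ehrenpreis and Mautner has remained open for a general group of real rank one, as has the problem for general pseudo-Riemannian symmetric spaces. Nor do we know of an answer for functions of uniform moderate growth on an adelic quotient. There, a growth condition and a finer topology are involved, so that Gurevich's theorem does not decide the question even in higher rank.

\subsection*{Results}
Our first main result is a combination of Thm.\ \ref{thm:sym} and Thm.\ \ref{thm:group}.

\begin{thmA}
Let $\sG$ be a connected semisimple Lie group with finite center.
\begin{enumerate}
\item Let $X$ be a symmetric space of $\sG$. If $X$ has split rank at most one, then spectral synthesis holds for the smooth sections of every homogeneous vector bundle on $X$. Otherwise, spectral analysis fails in $C^\infty(X)$.
\item In particular, two-sided spectral synthesis holds in $C^\infty(\sG)$ if and only if $\sG$ has real rank at most one.
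\item One-sided spectral analysis fails in $C^\infty(\sG)$, unless $\sG$ is compact.
\end{enumerate}
\end{thmA}

The second one, Thm.\ \ref{thm:aut}, is its global counterpart.

\begin{thmB}
Let $G$ be a connected semisimple group over a number field $F$. If $G$ has $F$-rank at most one, then every closed $G(\A)$-invariant subspace of $C^\infty_{umg}(G(F)\backslash G(\A))$ is the closure of the automorphic forms which it contains. If the $F$-rank is at least two, then there is a non-zero closed $G(\A)$-invariant subspace which contains no non-zero automorphic form.
\end{thmB}

Let us indicate the two arguments behind these results. (1): In rank one we need no Paley--Wiener theorem and no classification of representations. A closed invariant subspace is stable under the wave equation of the Casimir operator. Once a $K$-type is fixed, a solution of this equation can be recovered, exactly or approximately, from finitely many scalar functions of time. To these we apply Schwartz's theorem. This is related to the transmutation operators of Delsarte and Levitan, with the propagation of singularities, respectively the pseudo-Laplacian of Lax and Phillips \cite{lp}, taking the place of explicit kernels. (2): In higher rank we construct two entire functions {\it of finite order} on $\C^2$, without common zeros, which nevertheless generate an ideal annihilated by a non-zero contour integral, see \S\ref{sect:ideal}. Because the order is finite, one may substitute elements of $\calZ(\g)$ into functions of this kind, with or without growth conditions. One construction therefore serves both theorems.

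\section{Notation and basic assumptions}

The letters $c,C$ denote positive constants, which may change from line to line. An entire function $P$ on $\C^r$ has {\it order at most} $M$ if $|P(x)|\le C\exp(C|x|^M)$. We shall use the Weierstrass factors ${\sf w}_m(y):=(1-y)\exp(y+\dots+y^m/m)$, which satisfy $|{\sf w}_m(y)|\le\exp(C|y|^{m+1})$.

\subsection{Lie groups}
Let $\sG$ be a connected semisimple Lie group with finite center, or the group of real points of a connected semisimple algebraic group. We fix a maximal compact subgroup $\sK$, with Cartan involution $\theta$ and decomposition $\g=\mathfrak k\oplus\mathfrak p$. With $B$ the Killing form, we give $\g$ the inner product $-B(\cdot,\theta\,\cdot)$ and put $\Delta:=\sum_iX_i^2$, summed over an orthonormal basis. On the $\tau$-isotypic component $V_\tau$ of a smooth representation $V$, $\tau\in\widehat\sK$, the operator $\Delta$ differs from the Casimir operator by a constant.

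Let $\h$ be a Cartan subalgebra of $\g_\C$ with Weyl group $W$. We fix generators ${\sf z}=({\sf z}_1,\dots,{\sf z}_r)$ of $\calZ(\g)$, corresponding to homogeneous basic $W$-invariants. They identify the set $\h^*/W$ of infinitesimal characters with $\C^r$.

\begin{defn}
A {\it variety} in a smooth representation $\calX$ is a closed invariant subspace $V$. We write $V^\fin$ for its space of $\sK$-finite, $\calZ(\g)$-finite vectors. {\it Spectral synthesis} (resp.\ {\it analysis}) holds in $\calX$ if $V^\fin$ is dense in $V$ (resp.\ non-zero) for every variety $V\neq0$.
\end{defn}

Recall that $\bigoplus_\tau V_\tau$ is dense in $V$. If $V$ contains a non-zero $\calZ(\g)$-finite vector, then some $V_\tau$ contains a joint eigenvector of $\calZ(\g)$, which is also an eigenvector of $\Delta$.

\subsection{Homogeneous spaces}
Let $\sG$ be connected, $\sH$ a closed subgroup, $X=\sH\backslash\sG$, and $\varrho$ a finite-dimensional representation of $\sH$. We let $C^\infty(X,\varrho)$ be the Fr\'echet space of smooth functions on $\sG$ with $f(hg)=\varrho(h)f(g)$, acted upon by right translation $R$.

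We call $X$ a {\it symmetric space} if $\sH$ is open in the fixed point group of an involution $\sigma$, which we may take to commute with $\theta$. Its {\it split rank} is the dimension of a maximal abelian subspace $\a_q$ of $\{Y\in\mathfrak p:\sigma Y=-Y\}$. One has $\sG=\sH\exp(\a_q)\sK$, cf.\ \cite{schl}, \S7.1.

\subsection{Wave operators}\label{sect:wave}
As a left-invariant operator, $\Delta$ is the Laplace--Beltrami operator of a complete left-invariant metric on $\sG$. We write $C_tf:=u(t)$ for the solution of
$$\partial_t^2u=\Delta u,\qquad u(0)=f,\qquad\partial_tu(0)=0.$$
By finite propagation speed, $C_t$ acts continuously on $C^\infty(\sG)$ and on $L^2_{loc}(\sG)$, and $C_t=R(c_t)$ for a distribution $c_t$ supported in the ball of radius $|t|$. Hence $C_t$ acts on all our spaces of smooth functions and, by the Hahn--Banach theorem, {\it preserves every variety}. It commutes with $\sK$, $\calZ(\g)$ and $\Delta$, and
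\begin{equation}\label{eq:cos}
C_{-t}=C_t,\qquad 2C_tC_s=C_{t+s}+C_{t-s}.
\end{equation}

\subsection{Adelic quotients}\label{sect:adelic}
Let $G$ be a connected semisimple group over a number field $F$. Restriction of scalars changes neither $[G]:=G(F)\backslash G(\A)$ nor the rank over the ground field, so we assume that $F=\Q$ and put $\sG=G(\R)$. Let $\|x\|:=\inf_{\gamma\in G(\Q)}\|\gamma x\|$ for an adelic group norm as in \cite{mw}, I.2.2. For an open compact subgroup $K_f\subset G(\A_f)$ and $a\in\N$, let
$$\calL_a:=L^2([G],\|x\|^{-a}dx)^{K_f},$$
with norm $\|\cdot\|_a$, and let $\calL_a^\infty$ be its Fr\'echet space of smooth vectors. By Sobolev's lemma, the space $\umg$ of functions of uniform moderate growth is the locally convex inductive limit of the $\calL_a^\infty$ over $a$ and $K_f$. Its varieties are understood to be $G(\A)$-invariant. For such a variety $V$, the space $V^\fin$ consists of the automorphic forms in $V$.

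Given $m$, for $s$ large one can write $\delta=\Delta^s\beta_1+\beta_2$ with $\beta_i\in C_c^m(\sG)$, cf.\ \cite{dl}. Therefore, for each $D\in\mathcal U(\g)$ there is an $s$, independent of $a$ and $K_f$, such that
\begin{equation}\label{eq:ell}
\|Df\|_a\le C\max_{j\le s}\|\Delta^jf\|_a,
\end{equation}
and $\calL^\infty_a$ is defined by the seminorms $\|\Delta^jf\|_a$.

The operator $C_t$ is a contraction of $L^2([G])$ and enlarges supports by at most $|t|$. Cutting $[G]$ into the sets $\{j\le\log\|x\|<j+1\}$, we see that its norm on $\calL_a$ grows at most exponentially in $|t|$. So, if $h$ is an even entire function, rapidly decreasing in every horizontal strip, we may put
$$\check h(t):=\frac1{2\pi}\int_\R h(\lambda)e^{i\lambda t}\,d\lambda,\qquad h[\Delta]:=\int_\R\check h(t)\,C_t\,dt.$$
This operator preserves varieties, and it is multiplicative in $h$ by \eqref{eq:cos}. If $\Delta f=-\lambda^2f$, then $h[\Delta]f=h(\lambda)f$. Shifting the contour gives $b$ and $C$, independent of $h$ and $j$, with
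\begin{equation}\label{eq:mult}
\|\Delta^jh[\Delta]f\|_a\le C\,\|f\|_a\sup_{|\im\lambda|\le b}(1+|\lambda|)^{2j+2}|h(\lambda)|.
\end{equation}
In particular, $h[\Delta]:\calL_a\ra\calL_a^\infty$ is continuous. For $N\in\N$ we put $e_\eps(\lambda):=\exp(-\eps\lambda^{2N})$. The $\check e_\eps$ are dilates of one function of integral $1$ and of super-exponential decay. Hence $e_\eps[\Delta]f\ra f$ as $\eps\ra0$, for all $f\in\calL_a^\infty$.

\begin{lem}\label{lem:series}
Let $z_1,\dots,z_d\in\calZ(\g)$ and $M>0$. For all large $N$ the following holds. If $P=\sum c_\alpha x^\alpha$ is entire of order at most $M$ on $\C^d$, then
$$P(z)e_\eps[\Delta]:=\sum_\alpha c_\alpha z^\alpha e_\eps[\Delta]$$
converges absolutely and defines a continuous operator on each $\calL_a^\infty$. If $P_R\ra1$ locally uniformly, with $|P_R(x)|\le C\exp(C|x|^M)$ uniformly in $R$, then $P_R(z)e_\eps[\Delta]f\ra e_\eps[\Delta]f$.
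\end{lem}
\begin{proof}
Choose $s$ such that \eqref{eq:ell} holds for all the $z_i$. They commute with $\Delta$, so \eqref{eq:ell} and \eqref{eq:mult} give
$$\|z^\alpha e_\eps[\Delta]f\|_a\le C^{|\alpha|}\max_{j\le s|\alpha|}\|\Delta^je_\eps[\Delta]f\|_a\le C^{|\alpha|+1}|\alpha|^{s|\alpha|/N}\|f\|_a,$$
and likewise with $\Delta^jf$ in place of $f$. By Cauchy's inequalities, $|c_\alpha|\le C^{|\alpha|+1}|\alpha|^{-|\alpha|/M}$. For $N>sM$, both assertions follow by dominated convergence.
\end{proof}

\section{Spectral synthesis along the wave equation}

\subsection{Functions of one variable}
Let $\calE:=C^\infty(\R)$, and let $\calF$ be the locally convex inductive limit of the spaces $L^2(\R,e^{-2a|t|}dt)$, $a\in\N$. For $\calY\in\{\calE,\calF\}$, the dual $\calY'$ is a convolution algebra; note that $\calF'=\bigcap_aL^2(\R,e^{2a|t|}dt)$. The Fourier transforms $\hat h(\lambda)=\int h(t)e^{-i\lambda t}dt$ of its elements are entire. If $\hat h(\lambda_0)=0$, then $\hat h/(\lambda-\lambda_0)$ is again such a transform, since $e^{-i\lambda_0t}h$ has a primitive in $\calY'$.

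\begin{lem}\label{lem:scalar}
Let $y\in\calY$. Suppose that for every $\lambda_0\in\C$ there is an $h\in\calY'$ with $h*y=0$ and $\hat h(\lambda_0)\ne0$. Then $y=0$.
\end{lem}
\begin{proof}
For $\calE$ this follows from Schwartz's theorem \cite{schwartz}, because the closed span of the translates of $y$ contains no exponential. For $\calF$ we use the classical method of Carleman; compare \cite{gilbert}.

Let $y\in L^2(\R,e^{-2a|t|}dt)$, $y_+:=y1_{t>0}$ and $y_-:=y_+-y$. The transforms $\hat y_\pm$ are holomorphic for $\mp\im\lambda>a$, bounded for $\mp\im\lambda\ge a+1$, and tend to $0$ as $\mp\im\lambda\ra\infty$. If $h*y=0$, then $k:=h*y_+=h*y_-$ decays super-exponentially at both ends, and $\hat y_\pm=\hat k/\hat h$. So, by our hypothesis, $\hat y_+$ and $\hat y_-$ are restrictions of one entire function $\Theta$.

Fix such an $h\neq0$, put $b:=a+2$, and normalize $h$ so that $|\hat h|\le1$ for $|\im\lambda|\le2b$. On this strip $-\log|\hat h|$ is non-negative and superharmonic. Its mean $m(x)$ over the disc of radius $b$ around $x\in\R$ therefore satisfies $m(x')\le4m(x)$ for $|x-x'|\le b$. As $\hat k$ is bounded on the strip and $\log|\Theta|$ is subharmonic, we get $\log|\Theta(\lambda)|\le C4^{|\re\lambda|/b}$ for $|\im\lambda|\le a+1$. Since $(\log4)/b<\pi/(2a+2)$, the Phragm\'en--Lindel\"of principle shows that $\Theta$ is bounded. Hence $\Theta=0$ and $y=0$.
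\end{proof}

For $\calE$, the following vector-valued version is known, cf.\ \cite{kt}. We prove it for both spaces at once.

\begin{prop}\label{prop:vector}
Every closed translation-invariant subspace $Y\subseteq\calY^n$ is the closure of the exponential polynomials which it contains.
\end{prop}
\begin{proof}
Let $\mathcal M:=\{m\in(\calY')^n:m*Y=0\}$, where $m*y:=\sum m_i*y_i$. By the Hahn--Banach theorem, $Y=\{y:\mathcal M*y=0\}$, and it suffices to show that $g\in\mathcal M$ whenever $g$ annihilates the exponential polynomials in $Y$.

Fix $\lambda_0\in\C$. Let $\mathcal O$ be the ring of holomorphic germs at $\lambda_0$, and let $\mathcal N\subseteq\mathcal O^n$ be the submodule generated by $\hat{\mathcal M}$. Let $D$ be a linear form on $\mathcal O^n$ which vanishes on $\mathcal N$ and depends only on a finite jet. The exponential polynomial $y_D$ defined by $(m*y_D)(t)=D(\hat m(\lambda)e^{i\lambda t})$, $m\in(\calY')^n$, then lies in $Y$. So $D(\hat g)=0$. By Krull's intersection theorem, $\hat g\in\mathcal N$.

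If $\mathcal N=0$, we are done. Otherwise, $\mathcal O$ being a discrete valuation ring, $\mathcal N$ has a basis $\hat m_1,\dots,\hat m_l$ with $m_j\in\mathcal M$. Write $\hat g=\sum c_j\hat m_j$ with $c_j\in\mathcal O$. By Cramer's rule, $c_j=\hat h_j/\hat h$ with $h,h_j\in\calY'$ and $h\ne0$. After dividing all of these by a power of $\lambda-\lambda_0$, we have $\hat h(\lambda_0)\ne0$. Now $h*g=\sum h_j*m_j$, so that $h*(g*y)=0$ for $y\in Y$. As $\lambda_0$ was arbitrary, Lem.\ \ref{lem:scalar} gives $g*y=0$.
\end{proof}

\subsection{A transfer principle}
Let $(\calX,\calY)$ be either $(C^\infty(X,\varrho),\calE)$ or $(\umg,\calF)$.

\begin{lem}\label{lem:transfer}
Let $V\subseteq\calX$ be a closed subspace, stable under all $C_t$. Let $\ell:V\ra\C^n$ be a linear map such that
$$\Phi f(t):=\ell(C_tf)$$
belongs to $\calY^n$ for all $f\in V$. Let $T:V\ra V$ commute with the $C_t$, and suppose that $T=\Psi\Phi$ for a continuous linear map $\Psi:\Cl_{\calY^n}(\Phi V)\ra\calX$. Then $T(V)$ lies in the closure of the space of $\Delta$-finite vectors of $V$.
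\end{lem}
\begin{proof}
Put $S_sy(t):=\frac12(y(t+s)+y(t-s))$. By \eqref{eq:cos}, $\Phi C_s=S_s\Phi$, and so $Y_0:=\Cl(\Phi V)$ is a space of even functions, stable under the $S_s$. By continuity, $\Psi(Y_0)\subseteq V$ and $\Psi S_s=C_s\Psi$ on $Y_0$.

Let $Y$ be the closed span of all translates of $Y_0$. The even part of the translate of $y\in Y_0$ by $s$ is $S_sy$. Hence taking even parts projects $Y$ continuously onto $Y_0$. By Prop.\ \ref{prop:vector}, the exponential polynomials in $Y_0$ are thus dense in $Y_0$. Each of them lies in a finite-dimensional subspace of $Y_0$ which is stable under the $S_s$. Its image under $\Psi$ therefore lies in a finite-dimensional subspace of $V$ which is stable under the $C_s$, and hence under $\Delta=\partial_s^2C_s|_{s=0}$.
\end{proof}

\section{An ideal of entire functions supported at infinity}\label{sect:ideal}

\subsection{Two functions without common zeros}
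The obstruction in higher rank will be the singular inner function $\exp(-e^{\pi z/2})$ of a strip, which is familiar from the primary ideals at infinity of Nyman and Korenblum. We place the strip on the graph of the entire function of finite order
$$\psi(z):=e^{i(z+i)^5}+e^{-i(z-i)^5},\qquad z=x+iy.$$
Since $\im(x+iv)^5=v(5x^4-10x^2v^2+v^4)$, there is an $x_0\geq 2$ such that for $x\ge x_0$
\begin{equation}\label{eq:psi}
|\psi|\le2\quad\text{if }|y|\le1,\qquad\qquad|\psi|\ge e^{4x^4(|y|-1)}-1\quad\text{if }1\le|y|\le2.
\end{equation}
For $x_1\ge x_0+1$, let $\Sigma:=\{x\ge x_1,\ |y|\le1\}$. A function $b$, holomorphic near $\Sigma$ with values in a Fr\'echet space, will be called {\it moderate} if each seminorm of $b(z)$ is $O(\exp(C|z|^C))$ on $\Sigma$, for some $C$. Let $\calI$ be the set of entire functions $\phi$ of finite order on $\C^2$ for which
$$z\mapsto\phi(z,\psi(z))\exp(e^{\pi z/2})$$
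is moderate. It does not depend on $x_1$. By \eqref{eq:psi}, it is an ideal in the ring of entire functions of finite order.

\begin{prop}\label{prop:pair}
There are $\phi_1,\phi_2\in\calI$ without common zeros.
\end{prop}
\begin{proof}
We take $\phi_1(z,w):=w-\psi(z)$ and construct $\phi_2$ in two steps.

{\it Step 1}: Put $q(z):=\exp(\frac\pi2(z+z^{-1}))$. For $x\ge x_0$ we have $e^{\pi x/2}\le|q|\le Ce^{\pi x/2}$ and $\arg q=\frac\pi2y(1-|z|^{-2})$. Consequently $\re q\ge\re e^{\pi z/2}$ if $|y|\le1$, and $\re q\ge0$ if $|y|\le1+\frac12x^{-2}$. If $1+\frac12x^{-2}\le|y|\le2$, then $|q|\le C|\psi|$ by \eqref{eq:psi}.

Let $0\le\eta\le1$ be smooth with bounded gradient, supported in $\{x\ge x_0,\ |y|\le2\}$ and equal to $1$ on $\{x\ge x_0+1,\ |y|\le\frac32\}$. Write $q\,\partial\eta/\partial\bar z=\omega_0+\omega_1$, where $\omega_0$ is the restriction to $x\le x_0+1$. By \eqref{eq:psi}, $\omega_0$ and $\omega_1/\psi$ are bounded and integrable. Their convolutions $s_0$ and $s_1$ with $1/(\pi z)$ are therefore bounded, and $\tilde q:=\eta q-s_0-\psi s_1$ is entire. The zero-free entire function $g:=e^{-\tilde q}$ satisfies
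\begin{equation}\label{eq:g}
|g|\le Ce^{C|\psi|}\quad\text{on }\C,\qquad\qquad|g(z)\exp(e^{\pi z/2})|\le C\quad\text{on }\Sigma.
\end{equation}

{\it Step 2}: We extend $g$ from the graph of $\psi$ to $\C^2$. Let $\kappa\in C_c^\infty(\C)$ be supported in the unit disc and equal to $1$ near $0$. The form $\omega:=g(z)\,\phi_1^{-1}\,\bar\partial(\kappa\circ\phi_1)$ is smooth and $\bar\partial$-closed. On the support of $\kappa\circ\phi_1$ we have $|g(z)|\le Ce^{C|w|}$ by \eqref{eq:g}. So $\omega$ and $g\cdot(\kappa\circ\phi_1)$ are square-integrable for the weight $\exp(-|(z,w)|^{M'})$, if $M'$ is large. By H\"ormander's theorem, \cite{horm}, Thm.\ 4.4.2, $\omega=\bar\partial v$ for a function $v$ which is square-integrable for a weight of the same kind. Then $\phi_2:=g\cdot(\kappa\circ\phi_1)-\phi_1v$ is entire, and it is of finite order by the mean value inequality. As $v$ is holomorphic near the graph, $\phi_2(z,\psi(z))=g(z)$. Hence $\phi_2\in\calI$, and $\phi_2$ does not vanish where $\phi_1$ does.
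\end{proof}

From now on, $M$ is a bound for the orders of $\phi_1$ and $\phi_2$.

\begin{cor}\label{cor:invariant}
Let $\chi:\C^2\ra\h^*$ be an injective affine map and $k\in\N$. There are finitely many entire functions $P_j$ on $\h^*/W=\C^r$, of order at most $M/k$ and without common zeros, such that each function $(z,w)\mapsto P_j(\chi(z^k,w^k))$ lies in $\calI$.
\end{cor}
\begin{proof}
Let $t$ be an indeterminate and write
$$\prod_{\zeta^k=\zeta'^k=1}(\phi_1+t\phi_2)(\zeta z,\zeta'w)=p_t(z^k,w^k).$$
The coefficients of $p_t$ are entire of order at most $M/k$. Let $\chi'$ be an affine left inverse of $\chi$, and let the $P_j$ be the coefficients of $\prod_{v\in W}p_t(\chi'(v\lambda))$, $\lambda\in\h^*$. Being $W$-invariant, they are entire functions of the basic invariants ${\sf z}(\lambda)$. Their order as such is at most $M/k$, because $|\lambda|\le C(1+|{\sf z}(\lambda)|)$. For every $\lambda$, each factor of the product is a non-zero polynomial in $t$, so the $P_j$ have no common zero. Finally, at $\lambda=\chi(z^k,w^k)$ the product is $\phi_1+t\phi_2$ times a polynomial in $t$ whose coefficients are of finite order.
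\end{proof}

\subsection{A linear form which annihilates the ideal}

\begin{lem}\label{lem:Lambda}
Let $\Omega(z):=\exp(e^{\pi z/2}-e^{z/2})$. There are $z_0\notin\Sigma$ and $c_0\in\C$ such that the integral
$$\Lambda(b):=c_0\int_{\partial\Sigma}b(z)\,\Omega(z)\,\frac{dz}{z-z_0},$$
which converges absolutely for moderate $b$, satisfies
$$\Lambda(1)=1\qquad\text{and}\qquad\Lambda\big(\phi(z,\psi(z))\,b(z)\big)=0\quad\text{for all }\phi\in\calI\text{ and all moderate }b.$$
\end{lem}
\begin{proof}
On $\Sigma$ we have $\re e^{z/2}\ge\cos(\frac12)e^{x/2}$, and $e^{\pi z/2}$ is purely imaginary for $y=\pm1$. This gives the convergence. For $\phi\in\calI$ the integrand decays doubly exponentially on all of $\Sigma$, so the integral vanishes by Cauchy's theorem.

It remains to find $z_0\notin\Sigma$ at which the Cauchy integral of $\Omega|_{\partial\Sigma}$ is non-zero. If there were none, then by the jump formula this Cauchy integral would represent $\Omega$ in the interior of $\Sigma$. So $\Omega$ would be bounded on $[x_1+1,\infty)$, which it is not.
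\end{proof}

\begin{rem}
The function $u(\xi_1,\xi_2):=\Lambda(e^{i(z\xi_1+\psi(z)\xi_2)})$ on $\R^2$ is non-zero and of exponential growth. For $N$ large, it is annihilated by the convolution operators with symbols $\phi_j(z,w)\exp(-z^{2N}-w^{2N})$, whose kernels decay super-exponentially. So spectral analysis on $\R^2$ also fails for functions of exponential growth, in contrast to Lem.\ \ref{lem:scalar}.
\end{rem}

\section{Main results: Symmetric spaces and adelic quotients}

\subsection{Spaces of cohomogeneity one}
Until \S\ref{sect:aut}, the group $\sG$ is connected.

\begin{prop}\label{prop:cohom}
Suppose that $\sK$ has an orbit of codimension at most one in $X=\sH\backslash\sG$. Then spectral synthesis holds in $C^\infty(X,\varrho)$ for every $\varrho$.
\end{prop}
\begin{proof}
Fix $\tau\in\widehat\sK$ and put $\calX_\tau:=C^\infty(X,\varrho)_\tau$. If $\sK$ has an open orbit, then $\calX_\tau$ is finite-dimensional and there is nothing to prove. So let the principal orbits be hypersurfaces.

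We give $X$ the complete $\sK$-invariant metric for which $\sG\ra X$ is a Riemannian submersion. Then $\Delta$ induces an operator on $X$ with the same scalar principal symbol as the Laplacian. By \cite{mostert}, the union $X_0$ of the principal orbits is the complement of at most two orbits, and $X_0/\sK$ is a connected one-dimensional manifold. Let $\sK_0$ be a principal isotropy group. A geodesic normal to the orbits, with arc length $r$, gives an open interval $J\ni0$ and a surjective equivariant local diffeomorphism $J\times(\sK_0\backslash\sK)\ra X_0$. After trivializing the bundle along $J$, a $\tau$-isotypic section over $X_0$ becomes a function $J\ra\C^n$, and
$$\Delta=\partial_r^2+A_1(r)\partial_r+A_0(r)$$
with smooth matrices $A_i$. Put $\ell(f):=(f,\partial_rf)|_{r=0}\in\C^{2n}$, and define $\Phi:\calX_\tau\ra\calE^{2n}$ by $\Phi f(t):=\ell(C_tf)$. It is continuous. We claim that it is a topological embedding.

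{\it Step 1}: The function $u(t)=C_tf$ solves $\partial_r^2u=\partial_t^2u-A_1\partial_ru-A_0u$ on $\R\times J$. This equation is hyperbolic with respect to $r$, and $\Phi f$ is the Cauchy datum of $u$. So, by the energy estimates, $\Phi f_j\ra0$ implies that $u_j\ra0$ in $C^\infty(\R\times X_0)$. In particular, $\Phi$ is injective.

{\it Step 2}: Let $\mathcal D$ be the space of $\tau$-isotypic, locally square-integrable sections $f$ for which $u(t)=C_tf$ is smooth on $\R\times X_0$. With the seminorms of $f$ in $L^2_{loc}(X)$ and of $u$ in $C^\infty(\R\times X_0)$, it is a Fr\'echet space. We show that $\mathcal D=\calX_\tau$.

Let $f\in\mathcal D$. The components of $u$ are scalar solutions of the wave equation on $\R\times\sG$. Suppose that the wave front set of one of them contains a covector over $(t,g)$. As this covector is characteristic, its spatial part $Y\in\g$ is non-zero. As $u$ is $\sK$-finite on the right and $\sH$-finite on the left, $Y$ is orthogonal to $\mathfrak k+\Ad(g^{-1}){\rm Lie}(\sH)$. So the geodesic from $g$ in the direction $Y$ projects to a curve in $X$ which is not tangent to the $\sK$-orbit of $\sH g$. This curve meets $X_0$, where $u$ is smooth. But the wave front set is a union of bicharacteristics, \cite{alpdo}, Thm.\ 26.1.1, and these project to geodesics. This is a contradiction, so $f$ is smooth. By the open mapping theorem, $\mathcal D=\calX_\tau$ holds topologically.

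{\it Step 3}: We conclude by the compactness--uniqueness argument of control theory, cf.\ \cite{blr}. Let $\Phi f_j\ra0$, and let $Q$ be a compact neighbourhood of $X\setminus X_0$. By Steps 1 and 2, $f_j\ra0$ in $\calX_\tau$ as soon as $\|f_j\|_{L^2(Q)}\ra0$. If the latter fails, we pass to a subsequence along which these norms are bounded below. Then $f_j/\|f_j\|_{L^2(Q)}$ is bounded in $\mathcal D=\calX_\tau$ and tends to $0$ on $X_0$. By the Arzel\`a--Ascoli theorem, a subsequence converges in $\calX_\tau$. Its limit has norm one in $L^2(Q)$ and vanishes on the dense set $X_0$, which is absurd. This proves the claim.

Now let $V$ be a variety. Then $\Phi V_\tau$ is closed, and Lem.\ \ref{lem:transfer} applies to $V_\tau$ with $T={\rm id}$ and $\Psi=\Phi^{-1}$. So the $\Delta$-finite vectors are dense in $V_\tau$. For a non-zero polynomial $p$, the kernel of $p(\Delta)$ in $\calX_\tau$ is $\calZ(\g)$-stable. It is finite-dimensional, since $\Phi$ embeds it into the kernel of $p(\partial_t^2)$. Hence these vectors belong to $V^\fin$.
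\end{proof}

\subsection{Symmetric spaces}

\begin{thm}\label{thm:sym}
Let $X$ be a symmetric space of $\sG$. If its split rank is at most one, then spectral synthesis holds in $C^\infty(X,\varrho)$ for every $\varrho$. Otherwise, $C^\infty(X)$ contains a non-zero variety without non-zero $\calZ(\g)$-finite vectors.
\end{thm}
\begin{proof}
Since $\sG=\sH\exp(\a_q)\sK$, Sard's theorem shows that $\sK$ has an orbit of codimension at most $\dim\a_q$. So the first assertion follows from Prop.\ \ref{prop:cohom}. Let now $\dim\a_q\ge2$.

{\it Step 1}: Two different edges of a closed Weyl chamber in $\a_q$ define distinct proper parabolic subgroups ${\sf Q}_1,{\sf Q}_2$, which contain a common minimal parabolic subgroup ${\sf MAN}$. Each $\sigma({\sf Q}_i)$ is opposite to ${\sf Q}_i$. Let $v_i$ span the top exterior power of the nilradical $\mathfrak u_i$ of ${\rm Lie}({\sf Q}_i)$. Then $B(v_i,\sigma v_i)\ne0$, and we put
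$$p_i(g):=\big|B(\Ad(\sigma(g)^{-1}g)v_i,\sigma v_i)\big|\big/\big|B(v_i,\sigma v_i)\big|.$$
This is a continuous function on $X$ with $p_i(1)=1$ and $p_i(gq)=|\det\Ad(q)_{\mathfrak u_i}|^2p_i(g)$ for $q\in{\sf Q}_i$. The two characters of ${\sf A}$ which appear here have linearly independent differentials, because each ${\sf Q}_i$ is determined by the ray through its differential.

For $s=(s_1,s_2)$ with $\re s_i>0$, the function $p^s:=p_1^{s_1}p_2^{s_2}$ is continuous, and it depends holomorphically on $s$ as an element of $C(X)$. It is right-${\sf MN}$-invariant and an eigenfunction of ${\sf A}$. As a distribution on $\sG$, it therefore has an infinitesimal character $\lambda(s)$, where $\lambda:\C^2\ra\h^*$ is affine and injective.

{\it Step 2}: Let $d$ bound the orders of ${\sf z}_1,\dots,{\sf z}_r$, and fix $k>2dM$. Choose $x_1$ so large that $\re z^k\ge1$ on $\Sigma$, and put
$$s(z):=(z^k,\ 2^k+1+\psi(z)^k).$$
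By \eqref{eq:psi}, $z\mapsto p^{s(z)}\in C(X)$ is defined and moderate. So we obtain a continuous function
$$f_0:=\Lambda(p^{s(z)}),\qquad f_0(1)=\Lambda(1)=1.$$

{\it Step 3}: Apply Cor.\ \ref{cor:invariant} to $k$ and $\chi(s_1,s_2):=\lambda(s_1,2^k+1+s_2)$, and write $P_j=\sum c_{j,\alpha}x^\alpha$. Let $\beta\in C_c^\infty(\sG)$ be of Gevrey class $2$. Then each $C^m$-norm of ${\sf z}^\alpha*\beta$ is at most $C^{|\alpha|+1}|\alpha|^{2d|\alpha|}$, whereas $|c_{j,\alpha}|\le C^{|\alpha|+1}|\alpha|^{-k|\alpha|/M}$. Hence $\beta_j:=\sum_\alpha c_{j,\alpha}\,{\sf z}^\alpha*\beta$ converges in $C_c^\infty(\sG)$. If a continuous function $f$ has infinitesimal character $\lambda$, then
\begin{equation}\label{eq:beta}
R(\beta_j)f=P_j(\lambda)R(\beta)f.
\end{equation}
We define the variety
$$V:=\{f\in C^\infty(X):R(\beta_j)R(g)f=0\ \text{ for all }j,\text{ all such }\beta\text{ and all }g\in\sG\}.$$
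The $P_j$ have no common zero, and the $\beta$ include an approximate identity. So, by \eqref{eq:beta}, $V$ contains no joint eigenvector of $\calZ(\g)$, and hence no non-zero $\calZ(\g)$-finite vector. On the other hand, \eqref{eq:beta} and Lem.\ \ref{lem:Lambda} give
$$R(\beta_j)R(g)f_0=\Lambda\big(P_j(\chi(z^k,\psi(z)^k))\,R(\beta)R(g)p^{s(z)}\big)=0.$$
Thus $V$ contains $R(\varphi)f_0$ for every $\varphi\in C_c^\infty(\sG)$, and $V\neq0$.
\end{proof}

\subsection{The problem of Ehrenpreis and Mautner}

\begin{thm}\label{thm:group}
\begin{enumerate}
\item If $\sG$ has real rank at most one, then spectral synthesis holds for the representation of $\sG\times\sG$ on $C^\infty(\sG)$. Otherwise, spectral analysis fails for it.
\item If $\sG$ is not compact, then $C^\infty(\sG)$ contains a non-zero closed right-invariant subspace without non-zero $\calZ(\g)$-finite vectors.
\end{enumerate}
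\end{thm}
\begin{proof}
Ad (1): The group $\sG$ is a symmetric space of $\sG\times\sG$, whose split rank is the real rank of $\sG$. Apply Thm.\ \ref{thm:sym}.

Ad (2): Finiteness under the left and under the right action of $\calZ(\g)$ are the same condition. So, by Thm.\ \ref{thm:sym}, we may assume that the real rank is one. Write $\sG={\sf NA}\sK$ and ${\sf A}=\{a_t\}$, where $a_t$ acts by $e^t$ on $\mathfrak n/[\mathfrak n,\mathfrak n]$. Put $t_k:=k\log2$, and let $\xi$ be a non-trivial unitary character of ${\sf N}$. A smooth function $f$, which is left-invariant under $\ker\xi$, is the sum of its Fourier coefficients
$$f_m(g):=\int_{{\sf N}/\ker\xi}f(ng)\,\xi(n)^{-m}dn,\qquad m\in\mathbb Z.$$
Let $V$ be the space of all such $f$ for which $f_m=0$ unless $m\in\{1,2,4,\dots\}$, and
\begin{equation}\label{eq:lacunary}
f_{2^k}(g)=e^{5^k}f_1(a_{t_k}g),\qquad k\ge1.
\end{equation}
It is closed and right-invariant. It is non-zero: if $f_1$ is $({\sf N},\xi)$-equivariant and of compact support modulo ${\sf N}$, then the functions defined by \eqref{eq:lacunary} have a locally finite sum.

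Let $f\in V_\tau$ be an eigenfunction of the Casimir operator. The function $y(t):=f_1(a_t\,\cdot)|_\sK$ takes its values in a finite-dimensional space. In Iwasawa coordinates, the eigenvalue equation reads $y''=cy'+A_0(t)y$, where $\|A_0(t)\|\le Ce^{2t}$ for $t\ge0$. The $f_m$ and their first derivatives are bounded on $\sK$, uniformly in $m$. So $|y(t_k)|+|y'(t_k)|\le Ce^{-5^k}$ by \eqref{eq:lacunary}. Gronwall's lemma now gives
$$|y(0)|+|y'(0)|\le C\exp(C4^k-5^k)\ra0.$$
Hence $y=0$, so $f_1=0$ and $f=0$.
\end{proof}

\begin{cor}
If $\sG$ has real rank at most one, then every closed two-sided ideal of the convolution algebra of compactly supported distributions on $\sG$ is an intersection of kernels of Casselman--Wallach representations.
\end{cor}
\begin{proof}
Such an ideal is the annihilator of a two-sided variety $V\subseteq C^\infty(\sG)$. By Thm.\ \ref{thm:group}, it is the annihilator of the two-sided translates of the $f\in V^\fin$. By Harish-Chandra's theory, each such $f$ is a matrix coefficient $\langle\pi(\cdot)v,\tilde v\rangle$. Here $\pi$ is the Casselman--Wallach globalization of the $(\g,\sK)$-module generated by $v=f$, and $\tilde v$ is evaluation at $1$. As $v$ and $\tilde v$ are cyclic, a distribution $\mu$ annihilates all two-sided translates of $f$ if and only if $\pi(\mu)=0$.
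\end{proof}

\subsection{Automorphic forms}\label{sect:aut}
We return to the notation of \S\ref{sect:adelic}. Our last main result is the following

\begin{thm}\label{thm:aut}
If $G$ has $F$-rank at most one, then spectral synthesis holds in $\umg$. Otherwise, spectral analysis fails in $\umg$.
\end{thm}

\subsubsection{The cusps in rank one}
Let the rank be one, and let $P=LN$ be a proper parabolic $\Q$-subgroup. Fix $K_f$ and $\tau$. All functions will be $K_f$-invariant and $\tau$-isotypic. Let $r:G(\A)\ra\R$ be the Harish-Chandra height of $P$, normalized by the Killing form, and let $\{a_r\}$ be the corresponding one-parameter subgroup of the split center of $L$. Let $\calH$ be the space of square-integrable functions on the compact space $N(\A)L(\Q)\backslash\{r=0\}$. We regard the normalized constant term
$$f_P(r):=e^{-\rho r}\int_{N(\Q)\backslash N(\A)}f(na_r\,\cdot)\,dn$$
as a function $\R\ra\calH$. The following facts are standard, see \cite{mw}, I.2.

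\begin{itemize}
\item[(a)] We have $(zf)_P=\gamma(z)f_P$, where $\gamma:\calZ(\g)\ra\calZ(\mathfrak l)$ is the Harish-Chandra homomorphism, and $\calZ(\mathfrak l)$ is integral over its image. In particular, $(\Delta f)_P=(\partial_r^2-D)f_P$, where $D\in\calZ(\mathfrak l)$ acts on $\calH$ as a self-adjoint elliptic operator, bounded below. By Weyl's law, the number of its eigenvalues $\mu\le R$ grows polynomially in $R$.
\item[(b)] For $r_0$ large, $P(\Q)\backslash\{r\ge r_0\}$ embeds into $[G]$ with relatively compact complement. So a function $\varphi:[r_0,\infty)\ra\calH$ defines a function $\iota\varphi$ on $[G]$, which vanishes on this complement and satisfies $(\iota\varphi)_P=\varphi$ for $r\ge r_0$. For suitable measures, $\iota$ is an $L^2$-isometry.
\item[(c)] Let $\eta(r)$ be smooth, $0$ for $r\le r_0$ and $1$ for $r\ge r_0+1$. For $f\in\calL_a^\infty$, the function $f^\flat:=f-\iota(\eta f_P)$ and its derivatives are rapidly decreasing. The map $f\mapsto f^\flat$ is continuous from $\calL_a^\infty$ to the smooth vectors of $L^2([G])$.
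\end{itemize}

Let $\calH^\flat\subseteq L^2([G])$ be the subspace on which $f_P(r)=0$ for $r>r_0+1$. Let $-\Delta^\flat$ be the self-adjoint operator on $\calH^\flat$ defined by the form $\|\nabla f\|^2$ on $H^1\cap\calH^\flat$. This is the pseudo-Laplacian of Lax--Phillips \cite{lp} and Colin de Verdi\`ere \cite{cdv}. We recall its basic property.

\begin{lem}\label{lem:pseudo}
The space $\calH^\flat$ has an orthonormal basis $\{v_j\}$ with $-\Delta^\flat v_j=\kappa_j^2v_j$ and $0\le\kappa_1\le\kappa_2\le\dots$. The number of $\kappa_j\le R$ grows polynomially in $R$.
\end{lem}
\begin{proof}
The orbits of $N(\R)$ shrink exponentially with $r$. The Poincar\'e inequality along them gives $\int_{r\ge r_1}|f|^2\le Ce^{-cr_1}\|\nabla f\|^2$ for $f\in H^1\cap\calH^\flat$ and $r_1\ge r_0+1$. Take for $r_1$ a large multiple of $\log R$. The rest of $[G]/K_f$ has injectivity radius at least $R^{-C}$. For $C'$ large, it can thus be covered, with bounded multiplicity, by polynomially many balls of radius $R^{-C'}$. If $f\ne0$ has mean zero on each of them, then $\|\nabla f\|>R\|f\|$. The claim follows from the min-max principle.
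\end{proof}

\subsubsection{Proof of Thm.\ \ref{thm:aut} in rank at most one}
We write the proof for rank one. It applies in rank zero as well, with $\calH=0$ and $\Delta^\flat=\Delta$. Let $V$ be a variety. We have to show that $V^{K_f}_\tau\subseteq\Cl(V^\fin)$. Let $\calH_R\subseteq\calH$ be the finite-dimensional sum of the eigenspaces of $D$ with $\mu\le R$, and put
$$V_R:=\{f\in V_\tau^{K_f}:f_P\text{ takes its values in }\calH_R\}.$$
This is a closed subspace. It is stable under the $C_t$, since the $\mu$-component of $(C_tf)_P$ solves $\partial_t^2\varphi=(\partial_r^2-\mu)\varphi$.

{\it Step 1}: We show that $\bigcup_RV_R$ is dense in $V_\tau^{K_f}$. The use of infinite products in the infinitesimal character to remove cuspidal data follows an idea of Beuzart-Plessis--Liu--Zhang--Zhu \cite{blzz}.

By (a), there is a polynomial $Q(x)=x^d+z_1x^{d-1}+\dots+z_d$ over $\calZ(\g)$ with $\gamma(Q)(D)=0$. For $\mu\in\C$, the element $\gamma(Q(\mu))$ is then divisible by $\mu-D$ in $\calZ(\mathfrak l)$. Hence the $\mu$-component of $(Q(\mu)f)_P$ vanishes for every $f$. For $R\ge1$ and $m$ large, put
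$$\Pi_R(x_1,\dots,x_d):=\prod_{\mu>R}{\sf w}_m\Big(-\sum_ix_i\mu^{-i}\Big),$$
the product being over the eigenvalues of $D$. By Weyl's law, $|\Pi_R(x)|\le\exp(\delta_R|x|^{m+1})$ with $\delta_R\ra0$, and $\Pi_R\ra1$ locally uniformly. Let $f\in V_\tau^{K_f}$. By Lem.\ \ref{lem:series}, for $N$ large the function
$$f_{R,\eps}:=\Pi_R(z_1,\dots,z_d)\,e_\eps[\Delta]f$$
is defined and lies in $V_\tau^{K_f}$, and it tends to $f$ if first $R\ra\infty$ and then $\eps\ra0$. For each $\mu>R$, the function $\Pi_R$ is $1+\sum x_i\mu^{-i}$ times an entire function of order at most $m+1$. So $f_{R,\eps}$ lies in the image of $Q(\mu)$. Therefore $f_{R,\eps}\in V_R$.

{\it Step 2}: Fix $R$. We now recover $f\in V_R$, up to a multiplier, from finitely many functions of time. Put $u(t):=C_tf$ and $\varphi(t,r):=u(t)_P(r)\in\calH_R$. Then
\begin{equation}\label{eq:KG}
\partial_r^2\varphi=\partial_t^2\varphi+D\varphi,\qquad\qquad(\partial_t^2-\Delta)u^\flat=S:=\iota(2\eta'\partial_r\varphi+\eta''\varphi).
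\end{equation}
Both $u^\flat(t)$ and $\Delta u^\flat(t)$ lie in $\calH^\flat$. By (c) and Green's formula, $u^\flat(t)$ is thus in the domain of $\Delta^\flat$, with $\Delta^\flat u^\flat=\Delta u^\flat$. So the functions $u_j(t):=\langle u^\flat(t),v_j\rangle$ satisfy
\begin{equation}\label{eq:ode}
u_j''+\kappa_j^2u_j=\langle S,v_j\rangle.
\end{equation}
They grow at most exponentially, together with their derivatives.

By Lem.\ \ref{lem:pseudo}, we may choose $m$ with $\sum_{\kappa_j\ge1}\kappa_j^{-2m-2}<\infty$, and then $N>m+1$. For $J$ so large that $\kappa_j\ge2$ for $j>J$, put
$$h_J(\lambda):=e_\eps(\lambda)\prod_{j>J}{\sf w}_m(\lambda^2/\kappa_j^2),\qquad k_j(\lambda):=\frac{h_J(\lambda)}{\kappa_j^2-\lambda^2}\quad(j>J).$$
These are even entire functions, and $h_J$ is rapidly decreasing in every horizontal strip. By the maximum principle, $|k_j(\lambda)|\le\sup_{|\lambda'-\lambda|\le2}|h_J(\lambda')|$. Hence $\check k_j$ decays super-exponentially, uniformly in $j$. Moreover, $\check k_j''+\kappa_j^2\check k_j=\check h_J$. We expand $u^\flat$ in the $v_j$, and for $j>J$ we integrate by parts using \eqref{eq:ode}. This yields
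\begin{equation}\label{eq:recover}
h_J[\Delta]f=\int_\R\Big(\check h_J(t)\,\iota(\eta\varphi(t))+\check h_J(t)\sum_{j\le J}u_j(t)v_j+\sum_{j>J}\check k_j(t)\langle S(t),v_j\rangle v_j\Big)dt.
\end{equation}

{\it Step 3}: Let $n:=2\dim\calH_R+J$ and
$$\ell(f):=\big(f_P(r_0),\ \partial_rf_P(r_0),\ \langle f^\flat,v_1\rangle,\dots,\langle f^\flat,v_J\rangle\big)\in\C^n.$$
Then $\Phi f(t):=\ell(C_tf)$ belongs to $\calF^n$. We define $\Psi:\calF^n\ra\umg$ as follows.

Let $y\in L^2(\R,e^{-2a|t|}dt)^n$. Then $\check e_\eps*y$ is smooth, and all its derivatives are $O(\|y\|e^{a|t|})$. Take its last $J$ components as $u_1,\dots,u_J$. Take the others as Cauchy data at $r=r_0$ for the first equation in \eqref{eq:KG}. This equation has constant coefficients and is hyperbolic with respect to $r$. By the energy estimate, its solution satisfies $|\varphi|+|\partial_r\varphi|\le C\|y\|e^{b(|t|+|r|)}$, where $b$ depends only on $a$ and $R$. Define $S$ by its formula in \eqref{eq:KG}. Using Bessel's inequality for the last term, we see that the right-hand side of \eqref{eq:recover} converges in some $\calL_{a'}$ and has norm $O(\|y\|)$ there. We let $\Psi y\in\calL_{a'}^\infty$ be its image under $e_\eps[\Delta]$. So $\Psi$ is continuous on each step of the inductive limit $\calF^n$, and hence continuous.

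Since $\check e_\eps*\Phi f=\Phi(e_\eps[\Delta]f)$, formula \eqref{eq:recover} shows that $\Psi\Phi=(h_Je_\eps^2)[\Delta]$ on $V_R$. By Lem.\ \ref{lem:transfer}, $(h_Je_\eps^2)[\Delta]f$ is a limit of $\Delta$-finite vectors of $V_R$. As $J\ra\infty$, it tends to $e_{3\eps}[\Delta]f$ by \eqref{eq:mult}, and this tends to $f$ as $\eps\ra0$. So the $\Delta$-finite vectors are dense in $V_R$.

Finally, let $p$ be a non-zero polynomial. The kernel of $p(\Delta)$ in $V_R$ is $\calZ(\g)$-stable by (a). The constant terms of its elements lie in the finite-dimensional solution space of $p(\partial_r^2-D)$ on $\calH_R$. Its elements with vanishing constant term lie in $\ker p(\Delta^\flat)$, which is finite-dimensional by Lem.\ \ref{lem:pseudo}. So this kernel is finite-dimensional, and it consists of automorphic forms. Together with Step 1, this proves the first assertion.\qed

\subsubsection{Proof of Thm.\ \ref{thm:aut} in higher rank}
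Let $P_0$ be a minimal parabolic $\Q$-subgroup, with Harish-Chandra height $H_0:G(\A)\ra\a_0$ and half-sum of roots $\rho_0$. As $\dim\a_0\ge2$, there are linearly independent $\varpi_1,\varpi_2\in\a_0^*$. For $s>0$ large, put
$$\lambda(z):=s\rho_0+iz\varpi_1+i\psi(z)\varpi_2,\qquad E_z(x):=\sum_{\gamma\in P_0(\Q)\backslash G(\Q)}e^{\langle\lambda(z)+\rho_0,H_0(\gamma x)\rangle}.$$
By \eqref{eq:psi}, for $z\in\Sigma$ the vector $\re\lambda(z)-s\rho_0$ stays in a bounded set, which is independent of $s$. So this Eisenstein series converges absolutely. By \cite{mw}, II.1.5, $z\mapsto E_z$ is holomorphic near $\Sigma$ with values in one space $\calL_a^\infty$, and termwise differentiation shows that its seminorms grow polynomially. Its infinitesimal character is $\chi(z,\psi(z))$ for an injective affine map $\chi:\C^2\ra\h^*$.

By reduction theory, a point $x$ far out in a Siegel set satisfies $\langle\rho_0,H_0(\gamma x)\rangle<\langle\rho_0,H_0(x)\rangle$ for all $\gamma\notin P_0(\Q)$. We fix such an $x$. By dominated convergence, the quotient of $E_z(x)$ by its term $\gamma=1$ tends to $1$ as $s\ra\infty$, uniformly on $\Sigma$. So we may fix $s$ such that $1/E_z(x)$ is bounded on $\Sigma$. Then $b(z):=E_z/E_z(x)$ is moderate, and
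$$f_0:=\Lambda(b)\in\calL_a^\infty,\qquad f_0(x)=\Lambda(1)=1.$$
Let $V\ne0$ be the closed span of the $R(g)f_0$, $g\in G(\A)$.

Let the $P_j$ be given by Cor.\ \ref{cor:invariant} for $\chi$ and $k=1$. By Lem.\ \ref{lem:series}, for $N$ large the operators $T_j:=P_j({\sf z})e_1[\Delta]$ are continuous on $\umg$. By Lem.\ \ref{lem:Lambda},
$$T_jR(g)f_0=\Lambda\big(P_j(\chi(z,\psi(z)))\,e_1[\Delta]R(g)b(z)\big)=0.$$
So every $T_j$ vanishes on $V$. If $V$ contained a non-zero automorphic form, it would contain an $f\neq0$ with an infinitesimal character $\lambda$ and with $\Delta f=-\nu^2f$ for some $\nu\in\C$. But then $T_jf=P_j(\lambda)e^{-\nu^{2N}}f$, which is non-zero for some $j$. Hence $V^\fin=0$.\qed

\end{document}
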